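\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{sit}[thm]{Situation}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sN}{\mathsf{N}}
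\newcommand{\bN}{\overline{\mathsf{N}}}
\newcommand{\bL}{\overline{\Lambda}}
\newcommand{\ve}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Multiplicities of Galois representations\\ in modular Jacobians of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimension of $J_1(M)[\m]$ for every level~$M$ and every maximal ideal~$\m$ of the Hecke algebra whose Galois representation is absolutely irreducible. The residue characteristic~$p$ is arbitrary, and $\m$ need not be ordinary. If $p^n$ exactly divides~$M$, $n\ge1$ and $T_p\in\m$, the multiplicity is $\max(n-a,0)+\max(n-b,0)$, where $a$ and~$b$ are read off from the action of inertia at~$p$.
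\end{abstract}

\section{Introduction}

Let $p$ be a prime not dividing~$N$, and let $\m$ be a maximal ideal of residue characteristic~$p$ of the Hecke algebra of $J=J_1(Np^n)$. If the Galois representation~$\rho$ attached to~$\m$ is absolutely irreducible, then $J[\m]$ is a direct sum of $r$ copies of~$\rho$ (see~\cite{blr}). One calls $r$ the multiplicity.

Work of Mazur, Ribet, Gross, Edixhoven and Buzzard gives $r=1$ in most cases with $n\le1$ (see~\cite{rs}). Wiese~\cite{wiese} proved that $r>1$ for ordinary~$\m$ in level $Np$, or $N$ if $p=2$, when $\rho$ is unramified at~$p$ with scalar Frobenius. For $p=2$ he assumed that $\rho$ comes from a form of weight one. Calegari and Geraghty~\cite{cg} showed that then $r=2$, if $p$ is odd and the level is minimal. For non-ordinary ideals in levels divisible by higher powers of~$p$, failures of multiplicity one were found by Mazur and Ribet~\cite{mr} and by Agashe, Ribet and Stein~\cite{ars}. The closest general results are Morra's \cite{morra1,morra2}. For odd~$p$ he computed the invariants of supersingular representations, and of generic extensions of principal series, under principal and Iwahori congruence subgroups. He transferred these to modular curves under the hypotheses of Emerton's local-global compatibility~\cite{emlg}.

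In this article we compute $r$ in all cases. If $n=0$ or $T_p\notin\m$, then $r=2$ when $\rho$ is unramified at~$p$ with scalar Frobenius, and $r=1$ otherwise. Most of the work concerns the case $n\ge1$, $T_p\in\m$, where we prove that
$$ r=(n-a)_++(n-b)_+ .$$
Here $x_+=\max(x,0)$, and $(a,b)$ is given by Table~\ref{tab} in terms of the Cartier dual $W$ of~$\rho$. We also prove that the multiplicity becomes $(n+1-n_1)_++(n+1-n_2)_+$ when $T_p$ is omitted from the Hecke algebra. In the table, $1\le j_1,j_2\le p-1$, the symbol $[S]$ is $1$ or~$0$ according as $S$ is true or false, and
$$c(j_1,j_2)=2-[j_1=1]-[j_2=p-1].$$

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|c|c|}
\hline
$W|_{I_p}$ & & $(n_1,n_2)$ & $(a,b)$\\
\hline
$\omega_2^h\oplus\omega_2^{ph}$ & $h=1$ & $(0,4)$ & $(0,4)$\\
 & $2\le h\le p-1$ & $(1,3)$ & $(0,3)$\\
any other pair of level $2$ & & $(2,2)$ & $(1,1)$\\
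\hline
$\omega^{j_1}\oplus\omega^{j_2}$ & $\dim W^{I_p}=2$ & & $(0,0)$\\
 & $\dim W^{I_p}=1$ & $(c(j_1,j_2),c(j_2,j_1))$ & $(0,1)$\\
 & $\dim W^{I_p}=0$ & & $(1,1)$\\
\hline
$\mat{\omega^{j_1}}{*}{0}{\omega^{j_2}}$, & $j_2<j_1$ & $(2,2)$ & $(1,1)$\\
wildly ramified, & $j_1\le j_2<p-1$ & $(c(j_1,j_2),4)$ & $(1,3)$\\
not tr\`es ramifi\'ee & $j_1>1$, $j_2=p-1$ & $(1,4)$ & $(0,3)$\\
 & $j_1=1$, $j_2=p-1$ & $(0,4)$ & $(0,4)$\\
\hline
$\mat{\omega^{j_1}}{*}{0}{\omega^{j_2}}$, & $j_2<p-1$ & $(2,4)$ & $(1,3)$\\
tr\`es ramifi\'ee & $j_2=p-1$, $p>2$ & $(1,5)$ & $(1,4)$\\
 & $p=2$ & $(1,5)$ & $(1,5)$\\
\hline
\end{tabular}
\caption{The local invariants.}\label{tab}
\end{table}

\subsection*{Overview}

In Section~\ref{tower} all levels $Np^n$ are assembled into a representation~$\pi$ of $\GL_2(\QQ_p)$. The integers $n_1,n_2$ will be the levels of its two new vectors. In Section~\ref{qexp} we embed $\pi$ into a module built from~$W$ (Theorem~\ref{kir}). This is a mod~$p$ form of the Kirillov model of Colmez and Wang~\cite{cw}, who prove injectivity modulo~$p$ under a genericity hypothesis. We deduce it in general from the unbounded denominators theorem~\cite{cdt}. That theorem has been applied to covers of modular curves by Yin and by Chi, Liu and Nie (see~\cite{cln}), and to torsion points in~\cite{tors}. The new vectors and the action of~$T_p$ on them are computed in Sections~\ref{irr} and~\ref{red}. Section~\ref{concl} contains the main result (Theorem~\ref{main}) and two corollaries.

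\subsection*{Notations}

We fix embeddings of $\Qbar$ into $\CC$ and~$\CC_p$. Let $G_p\supset I_p$ be the decomposition and inertia groups, $\cyc$ the $p$-adic cyclotomic character, $\omega$ its reduction, $H$ its kernel in~$G_p$, and $\omega_2$ a fundamental character of level~$2$. Coefficients lie in a finite field~$\FF$ of characteristic~$p$, which we enlarge whenever convenient. An extension of $\psi_2$ by~$\psi_1$ is tr\`es ramifi\'ee if $\psi_1=\omega\psi_2$ and its class in $\QQ_p^\times\otimes\FF$ is not in $\ZZ_p^\times\otimes\FF$.

Put $G=\GL_2(\QQ_p)$ and $K=\GL_2(\ZZ_p)$. Let $I\supset I_1$ be the Iwahori subgroup and its pro-$p$ radical, $K(p^k)$ the principal congruence subgroups, and $K_1(p^n)$ the subgroup of matrices congruent to $\mat{*}{*}{0}{1}$ modulo~$p^n$. Characters of~$G_p$ are viewed as characters of~$\QQ_p^\times$, with $p$ corresponding to a geometric Frobenius, and of~$G$ via the determinant. We write
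$$ d(x)=\mat{x}{0}{0}{1},\quad \nu(x)=\mat{1}{x}{0}{1},\quad \bar\nu(x)=\mat{1}{0}{x}{1},\quad w=\mat{0}{1}{1}{0},\quad \varphi=d(p),\quad \beta=\varphi^{-1},\quad \Pi=w\varphi,$$
$\Gamma=d(\ZZ_p^\times)$, $\gamma=d(1+p)$, $\sN=\nu(\QQ_p)$, $\sN_k=\nu(p^k\ZZ_p)$, $\bN_k=\bar\nu(p^k\ZZ_p)$ and $P=d(\QQ_p^\times)\sN$. In the group ring we put $\cA=\FF[\beta^{\pm1}]$, $t=\nu(1)-1$, $\bar t=\bar\nu(p)-1=\Pi t\Pi^{-1}$ and
$$U=\sum_{x=0}^{p-1}\nu(x)\varphi=t^{p-1}\varphi.$$
Representations of~$G$ over~$\FF$ are smooth.

\subsection*{Situation}

The following is assumed throughout.

\begin{sit}\label{sit}
Let $p$ be any prime, $p\nmid N$ and $n\ge0$. Let $J$ be the Jacobian of the model of $X_1(Np^n)$ on which $\infty$ is rational. Let $\TT$ be generated by all $T_m$ and the diamond operators, acting by Picard functoriality. Let $\m$ be the kernel of a homomorphism $\TT\to\FF$ whose Galois representation~$\rho$ is absolutely irreducible. We write $\m^{(p)}$ for its intersection with the subring generated by the diamond operators and the $T_m$ with $p\nmid m$. Finally, $W=\Hom(\rho,\omega)|_{G_p}$.
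\end{sit}

The other usual conventions differ from this one by the Atkin--Lehner involution and give the same multiplicities.

\section{Hecke algebras, Jacobians and new vectors}\label{tower}

The group $\GL_2(\mathbb{A}_f)$ acts on the field of modular functions with cyclotomic coefficients (\cite{shimura}, Chapter~6). We normalise the action, by a central twist, as follows: $g\in\GL_2(\QQ)^+$ acts by $F\mapsto F\circ g^{-1}$, and $d(x)$, $x\in\widehat{\ZZ}^\times$, acts on the coefficients by raising roots of unity to the power~$x$. For $K'\subseteq K$ open, let $X_{K'}$ be the projective curve over~$\QQ$ of level $K'$ at~$p$ and $K_1(N)$ away from~$p$. Then $J$ is the Jacobian of $X_{K_1(p^n)}$. Put
$$\cH=\varinjlim_{K'}\Pic^0(X_{K'})(\Qbar)[p]\otimes\FF .$$
Let $\TT'$ be the abstract ring generated by the $T_m$ with $p\nmid m$ and the centre of $\GL_2(\mathbb{A}_f)$. Let $\n\subset\TT'\otimes\FF$ be the maximal ideal given by our eigenvalues.

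By Carayol~\cite{carayol}, $\rho$ deforms to each localised Hecke algebra of finite level, and the Galois action on the localised Tate module factors through the matrix algebra of this deformation. Hence $\cH_\n=\rho_{\TT}\otimes Y$, where $\rho_\TT$ is the limit of these deformations, the tensor product is over the Hecke algebra, and $Y$ is a representation of~$G$. We put $\pi=Y[\n]$, so that $\cH[\n]=\rho\otimes\pi$. The centre of~$G$ acts through diamond operators, and the central character of~$\pi$ is $\zeta=\omega^{-1}\det W$.

\begin{prop}\label{inj}
If $p\le3$, then $N\ge5$. For every open $K'\subseteq K$ one has $(\Pic^0(X_{K'})[p]\otimes\FF)_\n=\cH_\n^{K'}$. The representation $Y$ is admissible, and injective as a representation of~$K$. If $\pi^K=0$, then $H^1(K,\pi)=0$.
\end{prop}

\pf
The cusps and~$H^0$ give abelian Galois representations, so they disappear on localising at~$\n$. Open modular curves have no~$H^2$. If $N\ge5$ or $p\ge5$, the stabilisers in the tower of open curves have order prime to~$p$. The Hochschild--Serre spectral sequence then gives the formula for the invariants and $H^1(K',\cH_\n)=0$ for all~$K'$, whence injectivity.

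If $p\le3$ and $N\le4$, then $X_1(Np^n)$ is dominated by a Galois cover of $X_1(12)$ of $p$-power degree which is \'etale outside the cusps. Taking invariants, the same argument would realise $\rho$ in $J_1(12)=0$.

Finally, let $\pi^K=0$, so that $Y^K=0$. A cocycle with values in~$\pi$ is the coboundary of some $y\in Y$, and $\n y\subseteq Y^K=0$.
\qed

Write $\pi_n=\pi^{K_1(p^n)}$. The multiplicity of~$\rho$ in $J[\m^{(p)}]$ is $\dim\pi_n$, and $r$ is the dimension of an eigenspace of~$T_p$ on~$\pi_n$. Here $T_p=U$ for $n\ge1$, and $T_p=U+\zeta(p)\beta$ for $n=0$. As usual, $U\pi_{n+1}\subseteq\pi_n$ for $n\ge1$.

\begin{lem}\label{new}
Let $\sigma$ be a representation of~$G$ without non-zero $\SL_2(\QQ_p)$-invariants. There are integers $n_i\ge0$ and vectors $g_i\in\sigma_{n_i}$ such that, for every~$n$, the $\beta^mg_i$ with $0\le m\le n-n_i$ form a basis of~$\sigma_n$.
\end{lem}

\pf
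Put $\cL_0=\sigma^{\Gamma\sN_0}$ and $\cL_\infty=\sigma^{\Gamma\bN_0}$. The group generated by $\Gamma$, $\sN_0$ and $\bN_n$ is $K_1(p^n)$ for $n\ge0$ and contains $\SL_2(\QQ_p)$ for $n<0$. So $\cL_0\cap\beta^n\cL_\infty$ is $\sigma_n$, respectively~$0$. It follows that $\beta:\sigma_n/\sigma_{n-1}\to\sigma_{n+1}/\sigma_n$ is injective, with $\sigma_{-1}=0$. Choose the $g_i$ by induction on~$n$.
\qed

We call the $n_i$ the \emph{conductors} of~$\sigma$. The $g_i$ form a basis of $\sigma^\Gamma$ over~$\cA$. If there are finitely many, the $\FF[\beta]$-module $\cL_0$ and the $\FF[\varphi]$-module $\cL_\infty$ glue to a vector bundle $\cE(\sigma)\cong\bigoplus\cO_{\PP^1}(-n_i)$ on the $\beta$-line.

Suppose that $\pi$ has two conductors $n_1\le n_2$. Put $\epsilon_1=[Ug_1\ne0]$ and $\epsilon_2=[Ug_2\notin\FF Ug_1]$. As $U\beta=0$ on~$\cL_0$, we get
\begin{equation}\label{ker}
\dim\pi_n[U]=(n+1-n_1-\epsilon_1)_++(n+1-n_2-\epsilon_2)_+ .
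\end{equation}

\begin{lem}\label{two}
If $\pi$ has finite length and only one infinite-dimensional constituent, counted with multiplicity, then this constituent is supersingular.
\end{lem}

\pf
Let $\theta$ be the character $\mat{*}{x}{py}{*}\mapsto\zeta_p^{x+y}$ of~$I_1$, with $\zeta_p$ a primitive $p$-th root of unity. By Proposition~\ref{inj}, the localised Tate module of level $K(p^2)$ is free over the group ring of $I_1/K(p^2)$. After extending scalars, it contains a $\TT'$-eigenvector on which $I_1$ acts by~$\theta$. The corresponding $\TT'$-eigenspace in the $p$-adically completed cohomology is saturated. So it is a lift of~$\rho$ tensored with the unit ball of an admissible unitary Banach representation whose reduction embeds in~$\pi$. This Banach representation has finite length, and one of its absolutely irreducible subquotients, say~$\mathcal{B}$, has a $\theta$-eigenvector.

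A $\theta$-eigenvector for $\sN_0$ and~$\bN_1$ in a continuous principal series vanishes at the two points of $\PP^1(\QQ_p)$ fixed by these groups, hence everywhere. One in a twist of the continuous Steinberg representation lifts to a function fixed by $\sN_1$ and~$\bN_2$. Such a function is locally constant, and averaging gives an eigenvector in the principal series. Thus $\mathcal{B}$ is not a subquotient of a unitary principal series. By \cite{cdp}, Theorem~1.9, its reduction is therefore supersingular or has the same constituents as a sum of two principal series.
\qed

\section{The $q$-expansion of a torsion point}\label{qexp}

Let $x\in\Pic^0(X_{K(p^k)})(\Qbar)[p]$ and $q_k=q^{1/p^k}$. On the component containing~$\infty$, represent $x$ by a divisor~$D$, and let $F$ be the function with divisor~$pD$ and leading coefficient~$1$. Its $q$-expansion has bounded denominators. By the Tate uniformisation and Weierstrass preparation, $F$ is a $p$-th power times an element of $1+q_k\cO_{\CC_p}[[q_k]]$. We denote this element, taken modulo $p$-th powers, by~$Q(x)$, and extend $Q$ linearly over~$\FF$. For $g\in\mathrm{Gal}(\Qbar/\QQ)$, the operator $g\,d(\cyc(g))$ preserves the component of~$\infty$ and acts on~$F$ by applying $g$ to its coefficients.

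\begin{prop}\label{ubd}
Let $V\subset\cH$ be a finite-dimensional subspace stable under $\Gamma$ and $\mathrm{Gal}(\Qbar/\QQ)$. If $Q(V)=0$, then the Galois action on~$V$ is abelian.
\end{prop}

\pf
Taking coordinates, we may assume $\FF=\FF_p$. Let $x\in V$, and choose $F$ holomorphic on the upper half plane. Then $F^{1/p}$ is a modular function for a subgroup of finite index in $\SL_2(\ZZ)$. Its coefficients lie in a number field and are integral at almost all places. At any finite place, $F$ is the $p$-th power of a Laurent polynomial times an integral power series with constant term~$1$. The $p$-th root of this series is integral. Away from~$p$ this is automatic, and above~$p$ it follows from $Q(g\,d(\cyc(g))x)=0$ for all~$g$. So $F^{1/p}$ has bounded denominators.

By \cite{cdt}, Theorem~1.0.1, and its extension to number fields given there, $F^{1/p}$ is invariant under some $\Gamma(M)$. Thus the restriction of~$x$ to the component of~$\infty$ dies on $X(M)$. It then comes from a homomorphism from the covering group to~$\mu_p$, and is defined over $\QQ(\mu_{Mp})$. We conclude because $\Gamma$ permutes the components transitively.
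\qed

Let $E=\CC_p^\flat$, with valuation ring~$\cO$ and maximal ideal~$\fp$, and let $\ve=(e^{-2\pi i/p^k})_k\in\cO$. We let $\varphi$ act by Frobenius and $\nu(x)$ by multiplication with~$\ve^x$, so that $t=\ve-1$. Put
$$\Omega=\varprojlim_k E/t^{-1/p^k}\cO .$$
The kernel of $E\to\Omega$ is~$\cO$. A non-zero element has a pole order $|x|>0$, normalised by $|t^{-s}|=s$. As $|\beta x|=|x|/p$, Laurent series in~$\beta$ act on~$\Omega$. For a finite $\FF[G_p]$-module~$V$ we put, with tensor products over~$\FF_p$,
$$\Omega(V)=(V\otimes\Omega)^H,\quad \Omega^\sharp(V)=(V\otimes E/\fp)^H,\quad V^\circ=(V\otimes\Fbar_p)^H,\quad \Lambda(V)=\Omega^\sharp(V)^\Gamma .$$
The group $P$ acts on the first two, with $\Gamma=G_p/H$. The map $\Omega^\sharp(V)\to\Omega(V)$ has kernel~$V^\circ$. We write $\Omega^c(V)$ for its image and $\bL(V)$ for the image of~$\Lambda(V)$.

Recall that $E^H$ is the completed perfection of $\FF_p((t))$ and has absolute Galois group~$H$. So $V\mapsto(V\otimes E)^H$ is exact. Moreover, $(V\otimes E)^H$ maps onto $\Omega^\sharp(V)$, since traces between finite extensions of~$E^H$ are surjective on maximal ideals. Multiplication by~$t^{1/p^k}$ defines a map $\Omega\to E/\fp$, so $\sN$ acts trivially on $\Omega(V)/\Omega^c(V)$. Clearly $\Omega(V)^{\sN}=0$, and
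\begin{equation}\label{ordin}
\Omega(V)^{\sN_0}=\{|x|\le1\}=t^{-1}V^\circ\oplus\{|x|<1\},\qquad Ux=0\iff|x|\le1-1/p .
\end{equation}
Here $U$ acts on the first summand as $\varphi$ does on~$V^\circ$, and is locally nilpotent on the second. Finally, the Artin--Schreier sequence for $E/\fp$ gives an injection
$$\partial:\Lambda(V)/(\varphi-1)\hookrightarrow H^1(G_p,V).$$

\begin{thm}\label{kir}
There is a $P$-equivariant injection $\pi\hookrightarrow\Omega(W)$.
\end{thm}

\pf
The group $1+q_k\cO_{\CC_p}[[q_k]]$ is that of big Witt vectors. Let $\pr$ be its projection onto the $p$-typical Witt vectors $\mathbf{W}(\cO_{\CC_p})$. Fontaine's maps give $\mathbf{W}_l(\cO_{\CC_p})/p=\cO/t^{1-1/p^l}$, with Verschiebung corresponding to $t^{1-1/p}\varphi^{-1}$ (\cite{bms}, Section~3). Dividing by~$t$, we obtain an isomorphism $\iota:\mathbf{W}(\cO_{\CC_p})/p\to\Omega[t]$. It turns Verschiebung into~$\varphi^{-1}$, and multiplication by~$[z^\sharp]$ into multiplication by~$z$.

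In level $K(p^k)$ put $\cK=\varphi^k\circ\iota\circ\pr\circ Q$. The substitution $q_k=q_{k+1}^p$ is Verschiebung, so $\cK$ does not depend on~$k$ and commutes with~$\varphi$. Multiplying $q_k$ by a root of unity is multiplication by its Teichm\"uller lift, so $\cK$ commutes with~$\sN$. For $g\in G_p$ we have $g(t)/t\equiv\omega(g)$ modulo~$t$, whence $\cK(g\,d(\cyc(g))x)=\omega(g)\,g\cK(x)$. Viewing $y\in\pi$ as a map $\rho\to\cH$, we see that $y\mapsto\cK\circ y$ is a $P$-equivariant map to~$\Omega(W)$.

Suppose $\cK\circ y=0$, and let $V$ be the span of the $\Gamma$-translates of~$y(\rho)$. As $\cyc(G_p)=\ZZ_p^\times$, we have $\cK(V)=0$. For $p\nmid m$, the usual coset decomposition of~$T_m$ expresses $Q(T_mx)$ as $\mathbf{F}_mQ(d(m)^{-1}x)$ plus terms in the images of $\mathbf{V}_l$ with $1<l\mid m$. Here $\mathbf{F}$ and $\mathbf{V}$ are the Frobenius and Verschiebung operators of the big Witt vectors. Now $\pr\,\mathbf{V}_l=0$, and $V$ is stable under~$T_m$, so $\pr\,\mathbf{F}_mQ(V)=0$. The maps $\pr\,\mathbf{F}_m$ identify the big Witt vectors with a product of copies of~$\mathbf{W}$. Hence $Q(V)=0$, and $y=0$ by Proposition~\ref{ubd}.
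\qed

From now on we regard $\pi$ as a subspace of~$\Omega(W)$.

\begin{prop}\label{tail}
If $W^{I_p}=0$, then $\pi^\Gamma\subseteq\bL(W)$. If $\dim W^{I_p}=1$, then $(\varphi-\lambda)\pi^\Gamma\subseteq\bL(W)$ for some $\lambda\in\FF^\times$.
\end{prop}

\pf
Let $x\in\pi^\Gamma$. Applying a power of~$\beta$, we may assume $x\in\pi_k$ with $k\ge2$. Let $A$ be the Hecke algebra of $Y^{K(p^k)}$ and $V=\Hom_\FF(\rho_\TT\otimes A,\omega)$, so that $V[\n]=W$. Composition with~$\cK$ gives an $A[\Gamma\sN_0]$-linear map $Y^{K(p^k)}\to\Omega(V)$.

As $Y$ is injective, $x$ is a norm: $x=\sum_l d(l)\,t^{p^k-1}z$ with $z\in Y^{K(p^k)}$ and $l$ running over $(\ZZ/p^k)^\times$. The image of $t^{p^k-2}z$ in $\Omega(V)$ has pole order at most~$2$. Its product with~$t$ is an element of $\Omega^\sharp(V)$. This element is fixed by $d(1+p^k\ZZ_p)$, because that group fixes $t$ modulo~$t^{p^k}$. Summing over~$l$ gives a lift $\tilde x\in\Lambda(V)$ of~$x$.

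We have $\n\tilde x\subseteq(V^\circ)^\Gamma$, and the socle of this $A$-module has dimension $\dim W^{I_p}$. If it is zero, then $\tilde x\in\Lambda(V)[\n]=\Lambda(W)$. If it is one, then $(V^\circ)^\Gamma$ is dual to a cyclic module, so $\varphi$ acts on it as an element $\tilde\lambda\in A$. The residue $\lambda$ of~$\tilde\lambda$ is the eigenvalue of~$\varphi$ on $(W^\circ)^\Gamma$. Then $(\varphi-\tilde\lambda)\tilde x$ is killed by~$\n$ and lifts $(\varphi-\lambda)x$.
\qed

\section{The locally irreducible case}\label{irr}

\begin{prop}\label{pirr}
Let $W$ be absolutely irreducible. Then $\pi$ has two conductors. In the first three rows of Table~\ref{tab}, the quadruple $(n_1,n_2;\epsilon_1,\epsilon_2)$ is $(0,4;1,1)$, $(1,3;0,1)$ and $(2,2;0,0)$, respectively.
\end{prop}

\pf
\emph{Step 1: a model.} Let $\tau\subseteq\pi$ be absolutely irreducible. It is not a character. As $W^\circ=0$, the operator $U$ is locally nilpotent on $\tau^{\sN_0}$, so $\tau$ is supersingular. By Breuil~\cite{breuil}, $\tau^{I_1}$ has a basis $v$, $v'=\Pi v$ such that $v'$ and~$v$ generate irreducible representations of~$K$ of dimensions $h$ and $h'=p+1-h$, with $1\le h\le p$. Since $wv'=\varphi v$, we have
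$$t^{h-1}\varphi v\in\FF^\times v',\qquad t^{h'-1}\varphi v'\in\FF^\times v .$$
Hence $v=\lambda t^{(p-1)h}\varphi^2v$ with $\lambda\in\FF^\times$, and $v\in\Omega^c(W)$. The operator $1-\lambda t^{(p-1)h}\varphi^2$ is bijective on $(W\otimes\cO)^H$, so $v$ has a lift $\tilde v\in(W\otimes E)^H$ satisfying the same equation. It follows that $\tilde v=t^{-h/(p+1)}e$ with $e\in W\otimes\Fbar_p$. Similarly $\tilde v'=t^{-h'/(p+1)}e'$, with $e'$ a multiple of~$\varphi e$.

Let $\Gamma$ act on~$v$ by~$\eta$. Comparing leading terms, we see that $G_p$ preserves the span of~$e$ over $\FF\otimes\Fbar_p$, and that $I_p$ acts on it by $\eta\omega_2^h$. By irreducibility, $e,e'$ is a basis of $W\otimes\Fbar_p$. So $\tilde v,\tilde v'$ is a basis of $(W\otimes E)^H$, and $v,v'$ generate $\Omega^c(W)$ under~$P$. Proposition~\ref{tail} now gives $\pi^\Gamma=\tau^\Gamma=\Lambda(W)$. As $\dim H^1(G_p,W)=2$, there are at most two conductors.

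Let $v_m$ be the image of $t^{-m}\tilde v$, and let $M$ be the span of the $v_m$, $m\ge0$. Define $v_m'$ and $M'$ likewise, and put $\cM=M\oplus M'$. Since $\gamma(t)=t+t^p+t^{p+1}$, we have, with $v_m=0$ for $m<0$,
\begin{equation}\label{gam}
(\gamma-1)v_m=-(h+m)v_{m-p+1}+\text{terms of lower index},
\end{equation}
and similarly for~$v'_m$. In particular, $\gamma$ fixes $\cM[t^{p-1}]$.

\emph{Step 2: a decomposition.} We claim that $\tau=\cM+\Pi\cM$ and $\cM\cap\Pi\cM=\tau^{I_1}$. For $p>2$ this is due to Pa\v{s}k\={u}nas~\cite{pas}. The space $M$ is the union of the $\FF[\sN_0]\varphi^{2k}v$, which are $I$-stable by the Iwahori decomposition. As $M$ is uniserial under~$\sN_0$, each $M[t^m]$ is $I$-stable. The same holds for~$M'$. The decomposition of~$G$ into double cosets of~$I$ gives the first equality.

For the second, we may assume $h\ge2$. Then $M'[t^h]=\FF[K]v'$ is fixed by $K(p)$, so $\bar tv_1'=0$. If the intersection were larger, it would contain some $x\notin\tau^{I_1}$ with $tx,\bar tx\in\tau^{I_1}$. From $x\in\cM[t^2]$ we get $\bar tx\in\FF v$. From $x\in\Pi\cM$ we then get $x\in\tau^{I_1}+\FF\Pi v_1'$. So $tx=0$ and $x\in\cM[t]=\tau^{I_1}$, a contradiction.

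Consequently, every $x\in\tau$ fixed by~$\bN_1$ can be written as
\begin{equation}\label{dec}
x=y+y'+x^-,\qquad y\in M,\quad y'\in M',\quad x^-\in\Pi(\cM[t^2]),\quad \bar ty'\in\FF v'.
\end{equation}
Here $t^2x^-=0$, and $\gamma$ fixes $x^-$ if $p$ is odd. We also note that $\sN_1$ and~$\bN_2$ fix $\cM[t^p]$ and $\Pi(\cM[t^p])$, as they consist of $p$-th powers in~$I_1$. Below, vectors fixed by~$\gamma$ are made $\Gamma$-invariant, for odd~$p$, by averaging over $d(\mu_{p-1})$.

A character of level two is uniquely of the form $\eta\omega_2^h$ with $1\le h\le p$. So we are in the third row of the table if and only if neither $v$ nor~$v'$ is fixed by~$\Gamma$. Otherwise we may assume that $v$ is fixed and $h\ge2$. Then $h=p$ corresponds to the first row and $h<p$ to the second.

\emph{Step 3: the third row.} Here $p$ is odd and $\pi_1=0$. For $l\in\mu_{p-1}$, the element $d(l)$ acts on~$v_m$ by $\eta(l)l^{-m}$ modulo lower terms, and conjugates $\bar\nu(p)$ to $\bar\nu(p/l)$. So $\bar t$ lowers indices by at least $p-2$. The space $M[t^{p-1}]$ contains a $\Gamma$-invariant vector $y\notin\FF v$, and $\bar ty\in\FF v$. Adding a multiple of $\Pi v_1'$ gives a vector fixed by $\Gamma$, $\sN_1$ and~$\bN_1$. The same construction in~$M'$ gives another one, and the two are independent modulo~$\Pi\cM$. Applying~$\beta$, we find $\dim\pi_2\ge2$. Moreover $U\pi_2\subseteq\pi_1=0$.

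\emph{Step 4: the second row.} Here $2\le h,h'\le p-1$, $\pi_0=0$ and $\pi_1=\FF v$. It suffices to show that $U\pi_2=0$ and $U\pi_3\ne0$. Decompose $x\in\varphi\pi_2$ as in~(\ref{dec}). Then $y+y'$ is killed by~$t^p$ and fixed by~$\gamma$, so it is killed by $t^{p-1}$ by~(\ref{gam}). Hence $U\beta x=t^{p-1}x=0$.

On the other hand, by~(\ref{gam}), some $x=v_{p-1}+\lambda\Pi v'_{p-1}$ is fixed by~$\gamma$. It is also fixed by $\sN_1$ and~$\bN_2$. Since $\bar t$ kills $M'[t^2]$, we have $t^{p-1}x=v$. After averaging, $\beta x\in\pi_3$ and $U\beta x=v$.

\emph{Step 5: the first row.} Here $h=p$, $\pi_0=\FF v$, and $Uv$ and $\beta v$ are non-zero multiples of~$v'$. It suffices to show that $U\pi_3\subseteq\FF v'$ and $U\pi_4\not\subseteq\FF v'$. As $\varphi U\beta^2=t^{p(p-1)}$, this amounts to the following statements.

(i) Some $X\in\tau^\Gamma$ fixed by $K(p^2)$ has $t^{p(p-1)}X\notin\FF v$.

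(ii) Every $x\in\tau^\Gamma$ fixed by $\sN_2$ and $\bN_1$ has $t^{p(p-1)}x\in\FF v$.

\noindent The space $\varphi(M[t^p])$ is fixed by $\sN_2$, $\bN_1$ and $d(1+p^2\ZZ_p)$. So its $K$-span, which contains $\Pi v_{p-1}$, is fixed by $K(p^2)$.

Let $p$ be odd, and put $X'=\varphi v_{p-1}+\sum_{l\in\mu_{p-1}}l^{-1}\ve^l\varphi v_1\in M'$. Its top index is $p^2-1$. Since $\gamma\ve^l\varphi v_1=\ve^l\varphi(v_1+lv)$, we have $(\gamma-1)X'=\varphi v+\sum_l\ve^l\varphi v=Uv$. So some $X=X'+\lambda\Pi v_{p-1}$ is fixed by~$\gamma$, and $t^{p(p-1)}X=\varphi v$. Averaging proves~(i).

For~(ii), use~(\ref{dec}). We may assume that $y$, $y'$ and $X'$ are fixed by $d(\mu_{p-1})$. Both $y$ and~$y'$ are fixed by~$\gamma$ and killed by~$t^{p^2}$. By~(\ref{gam}), the top index of~$y$ is at most $p(p-1)$, and that of~$y'$ is less than $p(p-1)$ or equal to $p^2-1$. We must exclude the last case. In it, some $z=X'-\lambda y'$ has top index $k(p-1)$ with $k\le p$, and $(\gamma-1)z\in\FF^\times v'$. If $k\ge2$, this contradicts~(\ref{gam}), as $h'=1$. If $k\le1$, then $z\in\FF[K]v'$ is fixed by~$\gamma$, again a contradiction.

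Let $p=2$. Then $\gamma v_1=\ve v_1$, so $X=\ve\varphi v_1$ is fixed by~$\Gamma$, and $t^2X=\ve\varphi v$. This proves~(i). For~(ii), use~(\ref{dec}) again. The space $M'[t^4]$ has the basis $v',\varphi v,\varphi v_1,X$, and $\gamma-1$ maps it onto $\FF\varphi v$, whereas $(\gamma-1)x^-\in\FF v'$. So $\gamma$ fixes $y$ and~$y'$. This gives $y\in M[t^3]$ and $y'\in\FF X+M'[t^2]$. The identity $\bar\nu(2)\nu(1)=\nu(1/3)\,\mathrm{diag}(1/3,3)\,\bar\nu(2/3)$ shows that $\bar tX=(\ve^3-\ve)\varphi v_1=\ve\varphi v\notin\FF v'$. Hence $y'\in M'[t^2]$ and $t^2x\in\FF v$.
\qed

\section{The locally reducible case}\label{red}

Choose $u\in E$ with $(u^\sharp)^{p-1}=-p$. Then $|u^{-1}|=1/p$ and $g(u)=\omega(g)\ve^{\kappa(g)}u$ for $g\in G_p$, where $-\kappa$ reduces to the Kummer cocycle of~$-p$. For a character~$\psi$ with $\psi|_{I_p}=\omega^j$ and $1\le j\le p-1$, let $e_\psi$ be a basis of~$\psi^\circ$. Then $\xi_\psi=u^{-j}e_\psi$ is $G_p$-invariant modulo~$u^{p-j}$, and so defines an element of~$\Lambda(\psi)$.

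\begin{lem}\label{char}
{\rm(a)} $\Omega(\psi)$ embeds into $(C^\infty(\QQ_p)/\FF)\otimes\psi\omega^{-1}$. The subspace $\Omega^c(\psi)$ corresponds to $C_c^\infty(\QQ_p)$ and lies in every non-zero $P$-stable subspace. Moreover $\Omega(\psi)^\Gamma=\FF((\beta))\xi_\psi$.

{\rm(b)} The class $\partial\xi_\psi$ is ramified. Together with the unramified classes it spans $H^1(G_p,\psi)$ if $\psi\ne\omega$, and $\ZZ_p^\times\otimes\FF$ if $\psi=\omega$.

{\rm(c)} $\bL(\psi)=\cA\xi_\psi$, and this has codimension $[j=p-1]$ in $\Omega^c(\psi)^\Gamma$.
\end{lem}

\pf
(a) Identify $t^{-p^k}e_\psi$ with the characteristic function of $p^k\ZZ_p$. This identifies $\Omega^c(\psi)$ with $C_c^\infty(\QQ_p)$. It is irreducible, since $\varphi$ increases pole orders without bound. Any $x\in\Omega(\psi)$ is determined by the cocycle $l\mapsto(\nu(l)-1)x\in C_c^\infty(\QQ_p)$, which is the coboundary of a unique function~$f$ with $f(0)=0$. If $x$ is fixed by~$\Gamma$, then $f$ is determined by the values $f(p^k)$, and these vanish for large~$k$.

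(b) On the stabiliser of~$u$ in~$I_p$, which is the absolute Galois group of $\Fbar_p((u))$, the class is that of an Artin--Schreier equation with a pole of order prime to~$p$. So it is ramified. If $\psi=\omega$, it is a corestriction from the unramified extension of degree~$p$, as $e_\psi$ is a trace. Hence it lies in $\ZZ_p^\times\otimes\FF$. Now use $\dim H^1(G_p,\psi)=1+[\psi=1]+[\psi=\omega]$.

(c) By~(a), $\Omega^c(\psi)^\Gamma$ is free of rank one over~$\cA$. If $\xi_\psi$ did not generate $\bL(\psi)$, it would be divisible by $\varphi-1$ after an unramified twist, and $\partial\xi_\psi$ would be unramified. The quotient $\Omega^c(\psi)^\Gamma/\bL(\psi)$ is cyclic and embeds in $H^1(\Gamma,\psi^\circ)$. On this group $\varphi$ is a scalar, and it vanishes unless $j=p-1$. If $j=p-1$, then $\Omega^c(\psi)^\Gamma$ contains $f(t^{-1})e_\psi$ for a polynomial~$f$ of degree $p-1$: take the function $x^{-1}$ on~$\ZZ_p^\times$ if $p>2$, and $t^{-1}e_\psi$ if $p=2$. It is not in $\bL(\psi)$, because $(\gamma-1)f(t^{-1})$ is a unit.
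\qed

Let $\psi_1,\psi_2$ have exponents $j_1,j_2$. Let $B(\psi_1,\psi_2)$ be the representation induced from the character $\psi_2\otimes\psi_1\omega^{-1}$ of the upper triangular Borel subgroup. It contains $\Omega^c(\psi_1)$, as the functions on the big cell. The group $d(\QQ_p^\times)$ acts on its quotient by $C_c^\infty(\QQ_p^\times)$ as $\psi_1\omega^{-1}\oplus\psi_2$. Counting the double cosets of $K_1(p^n)$ which support an invariant function shows that its only conductor is $c(j_1,j_2)$.

Its irreducible quotient $\tau(\psi_1,\psi_2)$ is $B(\psi_1,\psi_2)$ itself if $\psi_1\ne\omega\psi_2$, and $\St\otimes\psi_2$ otherwise. For a subspace $L\subseteq\Hom(\QQ_p^\times,\FF)$, let $\St_L$ be the space of locally constant functions on $\QQ_p^2\setminus\{0\}$ satisfying $F(xv)=F(v)+\lambda(x)$ for some $\lambda\in L$, modulo constants. It is an extension of the trivial representation~$L$ by $\St=\St_0$. We call $(\psi_1,\psi_2)$ \emph{special} if $\psi_1=\omega\psi_2$ and $\psi_2$ is unramified.

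\begin{lem}\label{ext}
Let $\sigma\supseteq\tau=\tau(\psi_1,\psi_2)$ be a representation without non-zero $\SL_2(\QQ_p)$-invariants such that $\SL_2(\QQ_p)$ acts trivially on $\sigma/\tau$. Then $\sigma=\tau$ if $\psi_1\ne\omega\psi_2$, and $\sigma=\St_L\otimes\psi_2$ for some~$L$ otherwise. The conductor $n(\sigma)$ is $c(j_1,j_2)$, except that it may be~$1$ instead of~$0$ for a special pair. In all cases
$$n(\sigma)+\dim\sigma^\Gamma/\Omega^c(\psi_1)^\Gamma=2-[j_1=1].$$
\end{lem}

\pf
The quotient $\sigma/\tau$ embeds in $H^1(\SL_2(\QQ_p),\tau)$. By Shapiro's lemma, $H^1(\SL_2(\QQ_p),B(\psi_1,\psi_2))$ is $0$ if $\psi_1\ne\omega\psi_2$, and $\Hom(\QQ_p^\times,\FF)$ otherwise. In the second case it surjects onto $H^1(\SL_2(\QQ_p),\St)$, because $H^2(\SL_2(\QQ_p),\FF)$ injects into the cohomology of the Borel subgroup. Indeed, by Moore~\cite{moore}, this $H^2$ is zero for odd~$p$. For $p=2$ it is spanned by the metaplectic class, which is non-trivial on $\{\pm1\}$. This gives the structure of~$\sigma$.

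Constituents which are ramified characters have no $d(\mu_{p-1})$-invariants, so they do not affect the conductor. The conductor of $\St$ is~$1$. The last formula is immediate for~$\tau$, and its left side is the same for $\tau$ and~$\sigma$.
\qed

\begin{prop}\label{struct}
Let $W$ be reducible. One can write it as an extension of $\psi_2$ by~$\psi_1$ in such a way that $\pi'=\pi\cap\Omega(\psi_1)$ is $G$-stable, and $\pi'$ and $\pi''=\pi/\pi'$ are as in Lemma~\ref{ext} for $(\psi_1,\psi_2)$ and $(\psi_2,\psi_1)$, respectively. Moreover $\pi\supseteq\Omega^c(W)$.
\end{prop}

\pf
For any filtration of~$W$, the space $\pi$ meets $\Omega$ of the sub or embeds into $\Omega$ of the quotient. By Lemma~\ref{char}~(a), $U$ has a non-zero eigenvalue on $\pi^{\sN_0}$. By~(\ref{ordin}), $\pi$ contains $t^{-1}e_{\psi_1}$ for some $\psi_1\subset W$. The functor of ordinary parts is right adjoint to parabolic induction (\cite{emord}, Theorem~4.4.6). So this vector gives a non-zero map $B(\psi_1,\psi_2)\to\pi$, whose image is $\tau=\tau(\psi_1,\psi_2)$.

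Now $\pi'$ is the preimage of $(\pi/\tau)^{\sN}=(\pi/\tau)^{\SL_2(\QQ_p)}$. Hence it is $G$-stable, and $\pi'/\tau$ is finite-dimensional by admissibility. By Lemma~\ref{two}, $\pi''\ne0$. So $\pi''\subseteq\Omega(\psi_2)$ contains $\Omega^c(\psi_2)$, and the same argument applies to it. Finally, write $x\in\Omega^c(W)$ as $tx'$ with $x'\in\Omega^c(W)$, and choose $y\in\pi$ with $x'-y\in\Omega(\psi_1)$. Then $x-ty\in\Omega^c(\psi_1)\subseteq\pi$.
\qed

\begin{prop}\label{tame}
Let $W$ be reducible and tamely ramified. Then the conductors of~$\pi$ are $c(j_1,j_2)$ and $c(j_2,j_1)$, and $U$ has rank $[j_1=1]+[j_2=1]$ on~$\pi_n$ for all $n\ge1$.
\end{prop}

\pf
Here $W^\circ=\omega^{j_1}\oplus\omega^{j_2}$ as a $\Gamma$-module, and $\Omega(W)=\Omega(1)\otimes W^\circ$. The pole orders on the invariants of the two summands lie in $j_1p^\ZZ$ and $j_2p^\ZZ$. Together with~(\ref{ordin}), this bounds the rank of~$U$. The bound is attained on $(t^{-1}W^\circ)^\Gamma$, which lies in~$\pi_1$ because $U$ is bijective on it.

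We have $\dim\pi_n\le\dim\pi'_n+\dim\pi''_n$. Unless $p=2$ and $\psi_1=\psi_2$, adjunction applied to $t^{-1}W^\circ$ shows that $\pi|_K$ contains $\tau(\psi_1,\psi_2)\oplus\tau(\psi_2,\psi_1)$. This gives the conductors if neither pair is special. Otherwise it remains to show that $\pi_0\ne0$, and that $\dim\pi_0=2$ if $p=2$.

The first claim is a form of Mazur's principle. Let $\psi\subset W$ be a character of exponent~$1$. Then $t^{-1}e_\psi\in\pi^I$, and $e_\psi$ is non-zero on $\rho^{I_p}$ by tameness. So there is a $p$-torsion point~$x$ of $\Pic^0(X_I)$ over $\QQ_p^{\mathrm{nr}}$, killed by~$\m^{(p)}$, such that the coefficient of~$q$ in $Q(x)$ is a unit. The special fibre of~$X_I$ has two components. Let $C\cong X_1(N)_{\Fbar_p}$ be the one through~$\infty$. Choose the function~$F$ attached to~$x$ to be a unit along~$C$, and let $m(x)\in\FF_p$ be its order along the other component. Then $m(T_\ell x)=(\ell+1)m(x)$ for $\ell\nmid Np$, so $m(x)=0$. Hence $dF/F$ is a non-zero holomorphic differential on~$C$ killed by~$\m^{(p)}$, and $\pi_0\ne0$.

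Now let $p=2$, so that $\rho$ is unramified at~$2$. A non-zero vector of~$\pi_0$ is not in $\beta\cL_0$, so it has pole order~$1$. We may therefore choose $x$ on $J_1(N)$. Write $dF/F=f\,dq/q$ modulo~$2$, so that $a_1(f)\ne0$. With $\phi$ the Frobenius on coefficients, define a function~$\Phi$ on~$X_I$ by
$$F^\phi(q^2)/F(q)^2=1+2\Phi .$$
The restriction $\Phi|_C$ does not change when $F$ is multiplied by the square of a function which is a unit along~$C$. So near any given point we may take $F$ to be a unit. Then $\Phi|_C$ is regular away from the supersingular points. At these the local equation of~$X_I$ is $z_1z_2=2$, so it has at most simple poles. Its product with the Hasse invariant is thus a form~$\Phi_1$ of weight one.

Logarithmic differentiation gives $q\,d\Phi/dq=f^2-f$ on~$C$, so $a_m(\Phi_1)=a_m(f)$ for odd~$m$. The same holds after applying a diamond operator. Therefore $a_1(s\Phi_1)=a_1(sf)$ for all $s\in\TT'$, and our eigenvalues occur in weight one. Multiplication by the Hasse invariant and $q\mapsto q^2$ then give two independent forms of weight two and level~$N$ killed by~$\n$. If $\dim\pi_0=1$, then $Y^K$ is dual to a cyclic module. So $T_2$ acts as an element of $\TT'\otimes\FF$ on $(J_1(N)[2]\otimes\FF)_\n$, and hence on the corresponding forms of weight two. This contradicts the $q$-expansion principle.
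\qed

In the rest of this section $W$ is wildly ramified. We write $j=j_2$, $\xi_k=\xi_{\psi_k}$ and $\psi=\psi_1/\psi_2$. Put $i=p$ if $W$ is tr\`es ramifi\'ee. Otherwise let $i\equiv j_1-j_2$ modulo $p-1$, with $1\le i\le p-1$.

\begin{lem}\label{lift}
There is a lift $x\in\Omega(W)^\Gamma$ of~$\xi_2$, having a non-zero $\cA$-multiple in $\bL(W)$, with
$$p\,|x|=j+i/p\ \text{ if } i+j\le p,\qquad p\,|x|=i+j\ \text{ if } i+j>p .$$
The image of $\bL(W)$ in $\bL(\psi_2)$ has codimension $[i+j=p]$.
\end{lem}

\pf
Let $e_1=e_{\psi_1}$, and let $e_2\in W\otimes\Fbar_p$ lift $e_{\psi_2}$. Changing $e_2$ alters the extension cocycle by an arbitrary unramified class. Choose $y\in\FF\otimes E$ with $(\varphi-1)(ye_\psi)=\xi_\psi$.

First let $i<p$. Then $|y|=i/p^2$, and $g\mapsto(g-1)ye_\psi$ is congruent modulo $u^{p-i}$ to a cocycle representing $\partial\xi_\psi$. For $\varphi(ye_\psi)=(y+u^{-i})e_\psi$ the same holds modulo $u^{p(p-i)}$. By Lemma~\ref{char}~(b), we can thus choose $e_1,e_2$ so that
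$$z=e_2+ye_1\qquad\text{and}\qquad z'=z+u^{-i}e_1$$
transform under~$G_p$ by~$\omega^j$, modulo $u^{p-i}$ and $u^{p(p-i)}$ respectively. For $x=u^{-j}z'+\alpha u^{-i-j}e_1$ with $\alpha\in\FF_p$, we find
\begin{equation}\label{err}
(g-1)x\equiv-\bigl(j+\alpha(i+j)\bigr)\kappa(g)\,t\,u^{-i-j}e_1\pmod{\fp}.
\end{equation}
Take $\alpha=-1$ if $i+j\le p$, and $\alpha=-j/(i+j)$ otherwise. Then $x$ has the stated pole order, and it lies in $\Lambda(W)$ if $i+j\ne p$.

If $i+j=p$, the right side of~(\ref{err}) is integral, and $\varphi$ acts on it by $\psi_1(p)$ modulo~$\fp$. So $x\in\Omega(W)^\Gamma$ and $(\varphi-\psi_1(p))x\in\Lambda(W)$. We must show that $\xi_2$ itself does not lift to $\bL(W)$. After an unramified twist, $\psi_1=\omega$. By Lemma~\ref{char}~(b), Tate duality pairs $\partial\xi_\psi$ non-trivially with $\partial\xi_2$, even after adding unramified classes to them. So no such modification of $\partial\xi_2$ comes from $H^1(G_p,W)$.

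Now let $i=p$, so that $\psi=\omega$. Both $t^{-1}e_\omega$ and $u^{-p}e_\omega$ lie in the line $\Omega(\omega)^\Gamma$, on which pole orders are powers of~$p$. Hence $t/u^p\equiv t_0$ modulo $u^{p-1}$ for some $t_0\in\FF_p^\times$. For suitable $e_1,e_2$ and $\lambda\in\FF$, the vector $z=e_2+\lambda ye_1$ satisfies $gz\equiv\omega^j(g)(z+\kappa(g)e_1)$ modulo~$u^{p-1}$. Put
$$x=u^{-j}z+(jt_0)^{-1}u^{-p-j}e_1 .$$
Using~(\ref{err}) with $i=1$ for the term involving~$y$, we get $(g-1)x\equiv\lambda'\kappa(g)e_1$ modulo~$\fp$, with $\lambda'=0$ unless $j=p-1$. The cocycle condition forces $\lambda'\in\FF$. Then $x-\lambda'z\in\Lambda(W)$ is the required lift.
\qed

\begin{prop}\label{wild}
Let $W$ be wildly ramified. Then $\pi$ has the two conductors
$$n_1=c(j_1,j_2)+[i=p,\ j=p-1],\qquad n_2=2+[j=p-1]+[i+j\ge p]+[i>j_1].$$
Moreover $\epsilon_1=[j_1=1]$, and $\epsilon_2=1$ if and only if $p=2$ or $(i,j)=(1,p-1)$.
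\end{prop}

\pf
\emph{Step 1: pole orders.} Let $x$ be as in Lemma~\ref{lift}. The vectors $\xi_1$ and~$x$ form a basis of $\Omega(W)^\Gamma=\pi^\Gamma\otimes_\cA\FF((\beta))$. Their pole orders are distinct modulo~$p^\ZZ$, so $|f_1\xi_1+f_2x|=\max(|f_1\xi_1|,|f_2x|)$. By~(\ref{ordin}), each of the two contributes one to the rank of~$U$ on~$\cL_0$ exactly when its pole order lies in $(1-1/p,1]\,p^\ZZ$. We shall see that the first new vector can be taken in~$\pi'$. This gives the stated $\epsilon_1$ and~$\epsilon_2$.

The line bundle $\cE(\pi)/\cE(\pi')$ is a subsheaf of $\cE(\pi'')$. Comparing the conditions $|fx|\le1$ and $|f\xi_2|\le1$, we find that its colength at $\beta=0$ is
$$\delta_0=[j=1]+[i+j>p].$$
The element $w$ maps $\cL_\infty$ for~$\pi$ onto $\cL_0$ for $\pi\otimes\zeta^{-1}$. This twist lies between $\Omega^c(W\otimes\zeta^{-1})$ and $\Omega(W\otimes\zeta^{-1})$, for which $(i,j)$ is replaced by $(i,p-j_1)$. So the colength at $\beta=\infty$ is
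$$\delta_\infty=[j_1=p-1]+[i>j_1].$$
Put $\mu=n(\pi'')+\dim\mathrm{coker}(\pi^\Gamma\to\pi''^\Gamma)$. The line bundle has degree $-(\mu+\delta_0+\delta_\infty)$. We shall prove that $n(\pi')$ is the asserted value of~$n_1$, and that $\mu$ equals
$$\mu_0=2-[j=1]+[j=p-1]+[i+j=p]-[j_1=p-1].$$
Then $\mu+\delta_0+\delta_\infty$ is the asserted value of~$n_2$. As $n_1\le n_2$, the extension $\cE(\pi)$ of the two line bundles splits, and the proposition follows.

\emph{Step 2: a lower bound.} By Lemmas~\ref{char}~(c), \ref{ext} and~\ref{lift}, replacing $\pi^\Gamma$ by its submodule $\bL(W)$ in the definition of~$\mu$ gives $\mu_0+[j_1=p-1]$. Since $\dim W^{I_p}=[j_1=p-1]$, Proposition~\ref{tail} yields $\mu\ge\mu_0$, with equality if $j_1\ne p-1$.

\emph{Step 3: the case $j_1=p-1$, with $p>2$ or $\psi_1\ne\psi_2$.} The cokernel defining~$\mu$ is a cyclic submodule of $H^1(\Gamma,\pi')$. As $C_c^\infty(\QQ_p^\times)$ is $\Gamma$-acyclic and $(\psi_1,\psi_2)$ is not special, Lemma~\ref{ext} shows that this group is killed by a polynomial in~$\beta$ of degree $[j_1=1]+[j=p-1]$. Here $[j_1=1]=[i+j=p]$, so it suffices to prove $n(\pi'')=c(j_2,j_1)=1-[j=1]$. This holds unless $(\psi_2,\psi_1)$ is special. In that case $p$ is odd, $\pi'^K=0$, and we need $\pi''^K\ne0$. If this failed, we would have $\pi^K=0$, and so $H^1(K,\pi')=0$ by Proposition~\ref{inj}. We show that $H^1(K,\pi')\ne0$.

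For $p\ge5$, the restriction $\pi'|_K$ is induced from $\omega\otimes\omega^{-1}$. The cocycle $\mat{*}{x_1}{0}{x_2}\mapsto x_1/x_2$ gives a non-zero class by Shapiro's lemma.

For $p=3$ we have $\pi'|_K=\St_L\otimes\omega$, and we claim $L\ne0$. Lift $e_{\psi_2}$ to $\Omega^\sharp(W)$. The image of the lift in $\Omega(W)$ lies in~$\pi'$. If it lay in $\Omega^c(\psi_1)$, then $W^\circ$ would have dimension two, and $W$ would be abelian, hence split. This proves the claim.

Let $\overline K=\mathrm{PGL}_2(\ZZ_3)$, with Borel subgroup~$\overline B$. The quotient $S_3$ of~$\overline K$ gives a class $\eta\in H^1(\overline K,\omega)$ which is non-zero on~$\nu(1)$. The Sylow subgroup $\ZZ_3\rtimes(1+3\ZZ_3)$ of~$\overline B$ has one-dimensional~$H^2$, and $\nu(1)$ has order~$3$ in its abelianisation. So the Bockstein of~$\eta$ spans $H^2(\overline B,\omega)=H^2(\overline K,C^\infty(\PP^1)\otimes\omega)$. Therefore this group maps to zero in $H^2(\overline K,\St\otimes\omega)$. The extension $\St_L$ is the push-out of an extension of~$L$ by $C^\infty(\PP^1)$, on which the centre can be made to act trivially because $p$ is odd. So the connecting map vanishes on $L\otimes\eta$, and $H^1(\overline K,\pi')\ne0$. This group injects into $H^1(K,\pi')$.

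\emph{Step 4: the case $p=2$, $\psi_1=\psi_2$.} After an unramified twist, $\psi_1=1$ and $\pi'=\St_L$. As $W$ is abelian, elements of $\Omega(W)$ are $W^\circ$-valued functions on~$\QQ_2$ modulo constants. The group $\Gamma$ acts on~$W^\circ$ by $e_2\mapsto e_2+\chi e_1$ for a non-zero homomorphism $\chi:\ZZ_2^\times\to\FF$. For any $\lambda\in\Hom(\QQ_2^\times,\FF)$ extending~$\chi$, the function $e_2+\lambda e_1$ is $\Gamma$-invariant. Its restriction to~$\ZZ_2^\times$, extended by zero, lies in $\Omega^c(W)$ and maps to $(1-\varphi)1_{\ZZ_2}$. So $\mu\le2$. If $\lambda\in L$, its restriction to $\QQ_2\setminus\ZZ_2$ lies in~$\pi$ and maps to $1_{\ZZ_2}$, so $\mu\le1$.

Suppose $\pi^K=0$. We show that such a $\lambda\in L$ exists. Since $\delta_0+\delta_\infty\ge2$, we have $\dim\pi^I=1$. Let $L_0=\Hom(\QQ_2^\times,\FF)$, which has dimension~$3$. By Proposition~\ref{inj}, for each $f\in\St_{L_0}$ there is a unique $y_f\in\pi$ with $(g-1)y_f=(g-1)f$ for all $g\in K$. Then $f\mapsto(\Pi-1)f-(\Pi-1)y_f$ induces a linear map $L_0\to\pi^I$. As $K$ and~$\Pi$ generate~$G$, its kernel lies in~$L$. So $\dim L\ge2$, and $L$ meets the plane of those $\lambda$ whose restriction to $\ZZ_2^\times$ lies in $\FF\chi$. But $\ord\notin L$, since the function $\min(\ord\,x_1,\ord\,x_2)$ is fixed by~$K$. Hence $L$ contains an extension of~$\chi$, and $\mu\le1$.

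If $W$ is tr\`es ramifi\'ee, then $\rho$ is not finite flat at~$p$ (\cite{serre}, Section~2.8), so $\pi^K=0$ and $\mu=1=\mu_0$. Otherwise $\mu=\mu_0=2$, and we have also shown that $\pi^K\ne0$.

\emph{Step 5: the conductor of~$\pi'$.} By Lemma~\ref{ext} we may assume that $(\psi_1,\psi_2)$ is special. If $W$ is tr\`es ramifi\'ee, then $\pi^K=0$ as above, and $n(\pi')=1$. Otherwise we need $n(\pi')=0$. For $p=2$ this follows from $\pi^K\ne0$ and $n_2>0$. For odd~$p$ we have $(i,j)=(1,p-1)$, so the vector~$z$ from the proof of Lemma~\ref{lift} lies in~$\Lambda(W)$. Its image $ye_1$ lies in~$\pi'^\Gamma$, and $(\varphi-\psi_1(p))ye_1$ is a non-zero multiple of~$\xi_1$, which generates $\Omega^c(\psi_1)^\Gamma$. So $\pi'^\Gamma\ne\Omega^c(\psi_1)^\Gamma$, and Lemma~\ref{ext} gives $n(\pi')=0$.
\qed

\section{Application to multiplicities}\label{concl}

\begin{thm}\label{main}
Assume Situation~\ref{sit}. Let $r$ be the multiplicity of~$\rho$ in $J_1(Np^n)[\m]$, and let $(n_1,n_2)$ and $(a,b)$ be as in Table~\ref{tab}.

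{\rm(a)} If $n\ge1$ and $T_p\in\m$, then $r=(n-a)_++(n-b)_+$.

{\rm(b)} If $n=0$ or $T_p\notin\m$, then $r=2$ if $\rho$ is unramified at~$p$ with scalar Frobenius, and $r=1$ otherwise.

{\rm(c)} The multiplicity of~$\rho$ in $J_1(Np^n)[\m^{(p)}]$ is $(n+1-n_1)_++(n+1-n_2)_+$.
\end{thm}

\pf
The conductors found in Propositions~\ref{pirr}, \ref{tame} and~\ref{wild} are those of the table. To see this in the wild case with $i<p$, note that $i=j_1-j_2$ if $j_2<j_1$, and $i=j_1-j_2+p-1$ otherwise. Lemma~\ref{new} gives~(c). Part~(a) follows from~(\ref{ker}), or in the reducible tame case from the rank of~$U$ in Proposition~\ref{tame}.

For~(b), note that $r\ge1$. Let $n\ge1$. The part of~$\pi_n$ on which $U$ is bijective is $(t^{-1}W^\circ)^\Gamma$, by~(\ref{ordin}) and because $\pi\supseteq\Omega^c(W)$. This space is $(\rho^\vee\otimes\Fbar_p)^{G_p}$, with $U$ acting as~$\varphi$. It has a two-dimensional eigenspace exactly when $\rho$ is unramified with scalar Frobenius.

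Let $n=0$. By the table, $\dim\pi_0\le1$ unless $p=2$ and $\rho$ is unramified at~$2$; for odd~$p$ the determinant of~$\rho$ is ramified. In the remaining case $\pi_0$ has dimension two, and all its non-zero vectors have pole order~$1$. So the projection $\pi_0\to t^{-1}W^\circ$ from~(\ref{ordin}) is bijective. It turns $T_2=U+\zeta(2)\beta$ into~$\varphi$, and we conclude as before.
\qed

The failures of multiplicity one at non-ordinary ideals can now be read off from the table.

\begin{cor}
Assume Situation~\ref{sit}, with $n\ge1$ and $T_p\in\m$. If $n=1$, then $r=2$ if $W$ is unramified, and $r=1$ otherwise. If $n=2$, then $r=1$ if and only if $W$ is tr\`es ramifi\'ee, or is wildly ramified with $j_1\le j_2<p-1$. In general $\max(n-1,2n-6)\le r\le2n$, so multiplicity one always fails for $n\ge3$.
\end{cor}

Part~(c) also answers the question raised at the end of Section~4 of~\cite{wiese}.

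\begin{cor}
Assume Situation~\ref{sit} and that $\rho$ is unramified at~$p$. Then the multiplicity of~$\rho$ is exactly~$2$ in $J_1(Np)[\m^{(p)}]$ if $p$ is odd, and in $J_1(N)[\m^{(2)}]$ if $p=2$.
\end{cor}

\pf
Here $W|_{I_p}=\omega\oplus\omega$, so $(n_1,n_2)$ is $(1,1)$ for odd~$p$ and $(0,0)$ for $p=2$.
\qed

\begin{thebibliography}{99}
\bibitem{ars} A.~Agashe, K.~Ribet, W.~Stein, \emph{The modular degree, congruence primes, and multiplicity one}, in: Number theory, analysis and geometry, Springer, 2012.
\bibitem{bms} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem{blr} N.~Boston, H.~Lenstra, K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem{breuil} C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\QQ_p)$, I}, Compositio Math. 138 (2003).
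\bibitem{cdt} F.~Calegari, V.~Dimitrov, Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025); numbering as in arXiv:2109.09040.
\bibitem{cg} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem{carayol} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem{cln} Z.~Chi, S.~Liu, P.~Nie, \emph{On the Manin constant}, arXiv:2610.25672.
\bibitem{cdp} P.~Colmez, G.~Dospinescu, V.~Pa\v{s}k\={u}nas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\QQ_p)$}, Camb. J. Math. 2 (2014); numbering as in arXiv:1310.2235.
\bibitem{cw} P.~Colmez, S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.
\bibitem{emord} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).
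\bibitem{emlg} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\QQ}$}, preprint, 2011.
\bibitem{mr} B.~Mazur, K.~Ribet, \emph{Two-dimensional representations in the arithmetic of modular curves}, Ast\'erisque 196--197 (1991).
\bibitem{moore} C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).
\bibitem{morra1} S.~Morra, \emph{Invariant elements for $p$-modular representations of $\GL_2(\QQ_p)$}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{morra2} S.~Morra, \emph{Sur les atomes automorphes de longueur $2$ de $\GL_2(\QQ_p)$}, Doc. Math. 22 (2017).
\bibitem{pas} V.~Pa\v{s}k\={u}nas, \emph{Extensions for supersingular representations of $\GL_2(\QQ_p)$}, Ast\'erisque 331 (2010).
\bibitem{rs} K.~Ribet, W.~Stein, \emph{Lectures on Serre's conjectures}, with appendices by B.~Conrad and K.~Buzzard, in: Arithmetic algebraic geometry, Amer. Math. Soc., 2001.
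\bibitem{serre} J.-P.~Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de $\mathrm{Gal}(\Qbar/\QQ)$}, Duke Math. J. 54 (1987).
\bibitem{shimura} G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton, 1971.
\bibitem{wiese} G.~Wiese, \emph{Multiplicities of Galois representations of weight one}, with an appendix by N.~Naumann, Algebra Number Theory 1 (2007); arXiv:math/0612318.
\bibitem{tors} \emph{Rational torsion of modular Jacobians}, preprint, arXiv:2612.16634.
\end{thebibliography}

\end{document}
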